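\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{cor}[thm]{Corollary}

\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\PMod}{PMod}
\DeclareMathOperator{\Lip}{Lip}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Tb}{\overline{\mathcal{T}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\p}[1]{\medskip\noindent{\bf #1}}

\begin{document}

\title{Virtual injections and genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a finite index subgroup of the mapping class group of a surface of genus $g$ does not inject into the mapping class group of a surface of smaller genus, however many punctures the latter has. Four small surfaces are true exceptions, and two more are left undecided. As a consequence we determine, apart from the case of the thrice-punctured torus, which mapping class groups are virtually subgroups of braid groups. We also bound from below the genus of any surface on which a finite index subgroup of a surface braid group acts faithfully. The method is to realize an injection by an algebraic family of curves, and then to obstruct that family.
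\end{abstract}

\maketitle

\section{Introduction}

This paper is about injective homomorphisms between finite index subgroups of mapping class groups when nothing is assumed about the size of the target.

Let $S_{g,n}$ be the orientable surface of genus $g$ with $n$ punctures, and let $\Mod(S_{g,n})$ be its group of isotopy classes of orientation preserving homeomorphisms. A group \emph{virtually embeds} in another if one of its finite index subgroups does.

\begin{thm}\label{main}
Suppose that $g=1$ and $n\ge 4$, or that $g\ge 2$ and $n\ge 1$, or that $g\ge 4$. If $\Mod(S_{g,n})$ virtually embeds in $\Mod(S_{h,k})$ for some $k$, then $h\ge g$.
\end{thm}

Six surfaces of positive genus are excluded. For $S_{1,0}$, $S_{1,1}$, $S_{1,2}$ and $S_{2,0}$ the conclusion is false, because the hyperelliptic involution makes their mapping class groups commensurable with those of punctured spheres. We do not decide the other two cases: for $S_{3,0}$ our argument gives only $h\ge 2$, and for $S_{1,3}$ it gives nothing.

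Virtual embeddings are well understood when the target is no larger than the source. Building on Ivanov's method \cite{iv2}, Bell--Margalit showed that an injection of a finite index subgroup of $\Mod(S_{0,m})$ into $\Mod(S_{0,m})$ is induced by a homeomorphism when $m\ge5$ \cite{bm}; see Behrstock--Margalit \cite{bem} and Shackleton \cite{sh} for other surfaces. For larger targets, Katayama--Kuno found numerical obstructions coming from right-angled Artin subgroups \cite{kk}. These disappear once $k$ is large. Much more is known for homomorphisms defined on the whole group, by work of Harvey--Korkmaz \cite{hk} and Aramayona--Souto \cite{as} in genus at least 3, and of De Pool--Huxford--Minahan--Schillewaert for braid groups \cite{dhms}. Those arguments use torsion or braid relations, which a finite index subgroup need not have.

Since the target may be arbitrarily large, we cannot compare curve complexes by counting. Instead we use a theorem of Daskalopoulos--Mese \cite{dm} to turn the injection into a morphism of moduli spaces. Theorem~\ref{main} is then deduced from the next two theorems. Here $\M_{g,n}$ is the moduli stack of smooth complex curves of genus $g$ with $n$ ordered marked points.

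\begin{thm}\label{high}
Let $g\ge2$ and $n\ge1$, and let $X$ be a connected finite \'etale cover of $\M_{g,n}$. If there is a generically finite morphism $X\to\M_{h,k}$, then $h\ge g$.
\end{thm}

Fix an elliptic curve $E$ with origin $0$, and let $U$ be the space of ordered triples of distinct points of $E-\{0\}$.

\begin{thm}\label{torus}
Let $X$ be a connected finite \'etale cover of $U$. No morphism $X\to\M_{0,k}$ is injective on fundamental groups.
\end{thm}

The proof of Theorem~\ref{high} plays the vanishing theorem of Looijenga and Ionel \cite{lo,io} against Faber's nonvanishing theorem \cite{fa}. This says nothing in genus one, where the tautological classes of source and target both vanish. The obstruction in Theorem~\ref{torus} is of a different kind: an injection would force every point of $E$ to be a torsion point.

\p{Artin groups.} Modulo their centers, the Artin groups of types $A_n$, $B_n$, $\widetilde A_{n-1}$ and $\widetilde C_{n-1}$ are finite index subgroups of $\Mod(S_{0,n+2})$ \cite{cc}. These are the groups studied in \cite{bm}. Each of them embeds in the mapping class group of some punctured sphere. Conversely, $\PMod(S_{0,m})$ is a direct factor of a pure braid group. So a group virtually embeds in one of these Artin groups if and only if it virtually embeds in a mapping class group of genus zero.

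\p{Applications.} Theorem~\ref{main}, together with the bound $h \geq 2$ for $S_{3,0}$, gives the following classification.

\begin{cor}\label{braid}
Let $(g,n)\neq(1,3)$. The following are equivalent.
\begin{enumerate}
\item $\Mod(S_{g,n})$ virtually embeds in a braid group.
\item $\Mod(S_{g,n})$ virtually embeds in an Artin group of type $A$, $B$, $\widetilde A$ or $\widetilde C$.
\item Either $g=0$, or $(g,n)$ is one of $(1,0)$, $(1,1)$, $(1,2)$, $(2,0)$.
\end{enumerate}
\end{cor}

Bigelow--Budney \cite{bb} and Korkmaz \cite{kor} deduced from the linearity of braid groups that the mapping class groups of spheres and of $S_{2,0}$ are linear. Soroko showed that $\PMod(S_{1,3})$ is the Artin group of type $D_4$ modulo its center, and so is linear as well \cite{so}. By Corollary~\ref{braid}, no further mapping class group can be proved linear by virtually embedding it in a braid group.

The method also applies to surface braid groups.

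\begin{cor}\label{surfbraid}
Let $\Sigma$ be an orientable surface of finite type and genus $g$, and let $n\ge 3$; if $\Sigma$ is the closed torus, let $n\ge4$. If the $n$-strand braid group of $\Sigma$ virtually embeds in $\Mod(S_{h,k})$, then
\[ h\ \ge\ \min\{g,\lfloor n/3\rfloor\}. \]
In particular, it virtually embeds in a classical braid group only if $g=0$.
\end{cor}

We do not classify virtual embeddings with $h \geq g$. In particular, we leave open the classification of those between punctured spheres of very different sizes.

\section{Background}

\p{Subgroups.} For a punctured surface $F$, let $\Mod(F)[3]$ be the group of mapping classes that fix each puncture and act trivially on $H_1(F;\Z/3)$. It is torsion free and has finite index. If one of its elements preserves a multicurve, then it preserves each curve and each complementary component, and it acts on each component either trivially or with infinite order \cite{iv}.

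We call a subgroup of $\Mod(F)[3]$ \emph{large} if it contains two independent pseudo-Anosov elements. The following is in \cite[Chapter 7]{iv} and \cite{mp}.

\begin{fact}\label{sub}
Let $\Lambda<\Mod(F)[3]$.
\begin{enumerate}
\item There is a $\Lambda$-invariant multicurve such that the image of $\Lambda$ in the mapping class group of each complementary component is trivial or contains a pseudo-Anosov element. The elements acting trivially on every component are multitwists about this multicurve.
\item If $\Lambda$ contains a pseudo-Anosov element, then $\Lambda$ is cyclic or large.
\item If $\Lambda$ is large, then so are its finite index subgroups and its nontrivial normal subgroups, and its centralizer in $\Mod(F)$ is finite.
\end{enumerate}
\end{fact}

In particular, two nontrivial normal subgroups of a large group do not commute, and so they intersect nontrivially.

\p{Pieces.} A \emph{piece} of $x\in\Mod(F)[3]$ is a pair $\alpha$ consisting of a pseudo-Anosov component $W$ of $x$, called the \emph{support}, and the pair of invariant laminations of $x$ on $W$. An element with no pieces is a multitwist. The next fact is a standard consequence of Nielsen--Thurston theory; see \cite{iv}.

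\begin{fact}\label{piece}
Let $\alpha$ be a piece of $x$, and let $H$ be its stabilizer in $\Mod(F)[3]$.
\begin{enumerate}
\item Every element of $\Mod(F)[3]$ that commutes with $x$ lies in $H$.
\item Restriction to the support defines a homomorphism $\chi:H\to\Z$, and $\chi(y)\ne0$ if and only if $\alpha$ is a piece of $y$.
\item Two pieces of commuting elements are equal or have disjoint supports.
\item $H$ centralizes an element of infinite order.
\end{enumerate}
\end{fact}

For the last item, take a multitwist about $\partial W$ if $W\ne F$, and take $x$ itself if $W=F$.

Bestvina--Bromberg--Fujiwara showed that $\Mod(F)$ has a finite index subgroup in which no element takes a curve to a different, disjoint curve \cite[Section 5]{bbf}. Intersect it with $\Mod(F)[3]$. If an element of the resulting group took the support $W$ of a piece to a disjoint subsurface, it would fix each curve of $\partial W$, and hence would preserve $W$. Thus:

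\begin{fact}\label{color}
There is a finite index subgroup of $\Mod(F)[3]$ no element of which takes the support of a piece to a disjoint subsurface.
\end{fact}

\p{Blocks.} The group $P=\pi_1(U)$ is the three-strand pure braid group of the punctured torus. By the Birman exact sequence it is the kernel of the forgetful map $\PMod(S_{1,4})\to\Mod(S_{1,1})$.

A \emph{block of genus $1$} is a finite index subgroup of $P\cap\Mod(S_{1,4})[3]$. For $g\ge2$, a \emph{block of genus $g$} is a finite index subgroup of $\Mod(S_{g,n})[3]$ for some $n\ge1$. By Fact~\ref{sub}, blocks are large.

A block $G$ is the fundamental group of a smooth quasi-projective variety $X_G$, which is a finite \'etale cover of $U$ or of $\M_{g,n}$. We will use the following properties.

\begin{fact}\label{block}
The variety $X_G$ is aspherical, and $G$ contains $\Z^3$. Every nonconstant morphism from a smooth connected curve to $X_G$ is nontrivial on fundamental groups.
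\end{fact}

Indeed, $\Z^3$ is generated by powers of twists about three disjoint curves; in genus one, take nested curves around two, three and four punctures. A morphism that is trivial on fundamental groups lifts to Teichm\"uller space. The lift is constant because Teichm\"uller space is a bounded domain.

\p{Harmonic maps.} Let $\T(F)$ be Teichm\"uller space with the Weil--Petersson metric, and let $\Tb(F)$ be its completion. The latter is a CAT(0) space. A multitwist fixes pointwise each stratum in which its curves are pinched. A geodesic from a point of $\Tb(F)$ to a point of $\T(F)$ lies in $\T(F)$ except possibly at its first point \cite{wo}. We need the following theorem of Daskalopoulos--Mese \cite[Corollary 1.3]{dm}.

\begin{thm}\label{DM}
Let $X$ be a complete K\"ahler manifold of finite volume with finitely generated fundamental group. Let $\rho:\pi_1(X)\to\Mod(F)$ be a homomorphism whose image contains two independent pseudo-Anosov elements. If there is a $\rho$-equivariant map $\widetilde X\to\T(F)$ of finite energy, then there is a $\rho$-equivariant pluriharmonic map $u:\widetilde X\to\T(F)$. If $u$ has real rank at least $3$ at some point, then $u$ is holomorphic or antiholomorphic.
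\end{thm}

\section{Subgroups of $\Mod(S_{h,k})$}

In this section we prove Theorem~\ref{main} and its corollaries. We assume Theorems~\ref{high} and~\ref{torus} and the following proposition, which is proved in Section~\ref{real}.

\begin{prop}\label{holo}
Let $G$ be a block, and let $\rho:G\to\Mod(F)[3]$ be an injection with large image. Then there is a morphism of varieties
\[ f:X_G\to\T(F)/\Mod(F)[3] \]
that is injective on fundamental groups and has finite fibers.
\end{prop}

The next result is a more flexible form of Theorem~\ref{main}.

\begin{prop}\label{sum}
Let $\Lambda_1,\dots,\Lambda_r$ be pairwise commuting subgroups of $\Mod(S_{h,k})$. Suppose that $\Lambda_i$ has a central subgroup $Z_i$ such that $G_i=\Lambda_i/Z_i$ is isomorphic to a block of genus $g_i$. Then $h\ge g_1+\dots+g_r$.
\end{prop}

\begin{proof}
We may replace each $\Lambda_i$ by a finite index subgroup. So we assume that $\Lambda=\Lambda_1\cdots\Lambda_r$ lies in $\Mod(S_{h,k})[3]$, and we choose a multicurve as in Fact~\ref{sub}. Passing to finite index subgroups again, we arrange that the image $\Lambda_F$ of $\Lambda$ lies in $\Mod(F)[3]$ for each complementary component $F$. Each $\Lambda_F$ is then trivial, cyclic or large.

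Suppose that $\Lambda_F$ is large. The images of the $\Lambda_i$ are commuting normal subgroups of $\Lambda_F$, so exactly one of them is nontrivial. In this case we say that $F$ \emph{belongs} to the corresponding index $i$. The image of $Z_i$ is central in $\Lambda_F$, hence trivial, and we obtain a surjection $G_i\to\Lambda_F$.

We claim that for each $i$, one of these surjections is injective. Otherwise let $N$ be the intersection of their kernels, with $N=G_i$ if no component belongs to $i$. Since $G_i$ is large, $N$ is nontrivial, and so $N$ is large. On the other hand, the preimage of $N$ in $\Lambda_i$ has abelian image on every component. Its commutator subgroup therefore consists of commuting multitwists. Thus $N$ is solvable, a contradiction.

We now have distinct components $F_1,\dots,F_r$ and injections $G_i\to\Mod(F_i)[3]$ with large image. Apply Proposition~\ref{holo} to each. By Theorem~\ref{high} if $g_i\ge2$, and by Theorem~\ref{torus} if $g_i=1$, the genus of $F_i$ is at least $g_i$. The $F_i$ are disjoint subsurfaces of $S_{h,k}$, and the proposition follows.
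\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\Gamma$ be a finite index subgroup of $\Mod(S_{g,n})$ that embeds in $\Mod(S_{h,k})$. If $g\ge2$ and $n\ge1$, or if $(g,n)=(1,4)$, then $\Gamma$ contains a block of genus $g$, and Proposition~\ref{sum} applies.

In the other cases we use subsurfaces. Let $c$ be an essential separating curve. The pure mapping class group of either side of $c$, relative to its boundary, injects into $\Mod(S_{g,n})$ \cite{pr2}. It is a central extension of the pure mapping class group of the surface obtained by turning $c$ into a puncture.

If $g=1$ and $n>4$, let $c$ surround $n-3$ of the punctures. The other side of $c$ gives a central extension of a block of genus $1$ inside $\Gamma$. If $n=0$ and $g\ge4$, let $c$ have genus $2$ on one side and genus $g-2$ on the other. The two sides give commuting central extensions of blocks of genus $2$ and $g-2$. In both cases Proposition~\ref{sum} gives $h\ge g$.
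\end{proof}

For $S_{3,0}$, the genus two side of a separating curve gives $h\ge2$. This completes the proof of Corollary~\ref{braid}.

\begin{proof}[Proof of Corollary~\ref{surfbraid}]
Let $r=\min\{g,\lfloor n/3\rfloor\}$, and suppose first that $\Sigma$ is not the closed torus. Choose $r$ disjoint one-holed tori in $\Sigma$ and put three strands in each. The pure braid groups of these subsurfaces commute, and each is a copy of $P$ that injects into the braid group of $\Sigma$ \cite{pr1}. For the closed torus, the four-strand pure braid group is $\Z^2\times P$, and $P$ injects into the braid group on $n\geq4$ strands by \cite{pr1}. Now apply Proposition~\ref{sum}.
\end{proof}

\section{Families of curves}\label{real}

We now prove Proposition~\ref{holo}. Write $X=X_G$, and identify $G$ with its image under $\rho$. Choose a smooth projective compactification $\overline X$ whose boundary is a simple normal crossings divisor. A \emph{meridian} is an element of $G$ represented by a small loop around a boundary component.

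To apply Theorem~\ref{DM} we must first control the meridians. For injections of mapping class groups of genus at least 3, the next lemma is closely related to Bridson's theorem on semisimple actions \cite{br}. In lower genus it genuinely depends on injectivity, since a block can surject onto a free group. Our argument belongs to the circle of fibration theorems for K\"ahler groups; compare \cite{dg}. Daskalopoulos--Mese have also developed a theory of infinite energy maps that addresses the same difficulty \cite{dm2}.

We use the following theorem of Totaro \cite[Theorem 2.1]{to}. On a smooth complex projective variety, let three nonzero connected effective divisors be pairwise disjoint, with proportional classes in rational cohomology. Then they are positive rational multiples of fibers of a morphism with connected fibers onto a smooth curve.

\begin{lem}[Meridians]\label{mer}
Every meridian is a multitwist of $F$.
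\end{lem}

\begin{proof}
Suppose that some meridian has a piece. This persists in finite covers of $X$, so we may assume that $G$ lies in the subgroup of Fact~\ref{color}. Next we cut $\overline X$ by general hyperplanes. By the Lefschetz theorem for quasi-projective varieties \cite{gm}, we may assume that $\dim X=2$ without changing $G$ or its meridians. The last statement of Fact~\ref{block} still holds.

Let $\alpha$ be a piece of a meridian, let $H$ be its stabilizer in $G$, and let $\chi:H\to\Z$ be as in Fact~\ref{piece}.

\emph{Step 1: a divisor associated to $\alpha$.}
Choose thin tubular neighborhoods $N_D$ of the boundary curves $D$ that meet only near the crossings. Put $N_D^*=N_D\cap X$. A \emph{cusp} is a component of the preimage of some $N_D^*$ in $\widetilde X$. The loop around $D$ is central in $\pi_1(N_D^*)$, so each cusp has a well-defined meridian. Cusps that meet have commuting meridians.

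Let $\Omega$ be a connected component of the union of the cusps whose meridian has the piece $\alpha$. Suppose that $x\in G$ and that $x\Omega$ meets $\Omega$. Then $\alpha$ and $x\alpha$ are pieces of commuting elements. By Facts~\ref{piece} and~\ref{color} they are equal. So $x\in H$ and $x\Omega=\Omega$.

It follows that $\Omega$ is a component of the preimage of
\[ N^*=\bigcup_{D\in\mathcal D}N_D^* \]
for some set $\mathcal D$ of boundary curves with connected union. Moreover, the image of $\pi_1(N^*)$ in $G$, which is the stabilizer of $\Omega$, lies in $H$. So $\chi$ defines a homomorphism $\pi_1(N^*)\to\Z$.

Let $\mu_D\ne0$ be its value on the loop around $D\in\mathcal D$. If a boundary curve $D'\notin\mathcal D$ crosses a member of $\mathcal D$, then the loop around $D'$ at that crossing has value $0$. Otherwise its meridian would have the piece $\alpha$, and $D'$ would be in $\mathcal D$.

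In $H_1(N_D^*)$, the sum of $D\cdot D$ times the loop around $D$ and of the loops around the other branches at the crossings of $D$ is zero. Applying $\chi$, we see that the divisor $\Theta=\sum_{D\in\mathcal D}\mu_DD$ satisfies
\begin{equation}\label{null}
\Theta\cdot D=0\qquad\text{for all }D\in\mathcal D.
\end{equation}

\emph{Step 2: three disjoint copies.}
By Fact~\ref{piece}, $H$ lies in the centralizer $C$ in $G$ of a mapping class of infinite order. By Fact~\ref{sub}, $C$ has infinite index in $G$. The group $\Mod(F)$ is residually finite \cite{gr}, so centralizers are closed in its profinite topology. Hence there is a normal subgroup $G_1$ of finite index in $G$ with $[G:G_1H]\ge3$.

Let $X_1\to X$ be the corresponding cover, and extend it to a morphism $\overline X_1\to\overline X$ of smooth projective surfaces. The preimage of $N^*$ has at least three components. Therefore so does the preimage of the support of $\Theta$.

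Write $\Theta=\Theta^+-\Theta^-$, where the two terms are effective and have no common component. Suppose that both are nonzero. The support is connected, so \eqref{null} gives
\[ (\Theta^+)^2=\Theta^+\cdot\Theta^->0. \]
By the projection formula, the pullback of $\Theta^+$ is then a sum of at least three disjoint divisors of positive square. This contradicts the Hodge index theorem.

So, after changing the sign of $\chi$, we may assume that $\Theta$ is effective. Its pullback has connected components $\Theta_1,\Theta_2,\Theta_3,\dots$, each of square zero by \eqref{null}. They are disjoint, so their classes are proportional by the Hodge index theorem. By Totaro's theorem, $\Theta_1$ has the support of a fiber of a fibration of $\overline X_1$ over a curve.

\emph{Step 3: a normal subgroup.}
Let $Y$ be a general fiber, and let $K$ be the image of $\pi_1(Y\cap X_1)$ in $G_1$. Over a Zariski open subset of the base, $X_1$ is a fiber bundle whose fundamental group surjects onto $G_1$. So $K$ is normal in $G_1$. It is nontrivial by Fact~\ref{block}, and is therefore large.

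But we may take $Y$ so close to $\Theta_1$ that $Y\cap X_1$ maps into $N^*$. Then $K$ is conjugate into $H$, and so it centralizes an element of infinite order. This contradicts Fact~\ref{sub}.
\end{proof}

Give $X$ a K\"ahler metric of Poincar\'e type along the boundary. Such a metric is complete, has finite volume, and dominates a smooth metric on $\overline X$.

\begin{lem}[Energy]\label{energy}
There is an equivariant Lipschitz map $\widetilde X\to\T(F)$.
\end{lem}

\begin{proof}
We regard equivariant maps to $\Tb(F)$ as sections of a flat bundle over $X$. Cover $\overline X$ by finitely many coordinate polydiscs $V_i$ adapted to the boundary. The image of $\pi_1(V_i\cap X)$ is generated by commuting meridians. These are multitwists by Lemma~\ref{mer}, so they have a common fixed point in $\Tb(F)$. This point gives a flat section $s_i$ over $V_i\cap X$.

Let $\{\phi_i\}$ be a smooth partition of unity on $\overline X$ subordinate to $\{V_i\}$. The function $d(s_i,s_j)$ is locally constant, and every point of $\overline X$ has arbitrarily small neighborhoods whose intersection with $X$ is connected. By compactness, $d(s_i,s_j)$ is bounded on the intersection of the supports of $\phi_i$ and $\phi_j$.

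Let $u_0(x)$ be the barycenter of the points $s_i(x)$ with weights $\phi_i(x)$. In a CAT(0) space the barycenter is 1-Lipschitz for the Wasserstein distance \cite{st}. So $u_0$ is a Lipschitz map to $\Tb(F)$.

It remains to push $u_0$ off the boundary. As $\T(F)$ is contractible, there is a smooth equivariant map $v:\widetilde X\to\T(F)$. Given a smooth function $\epsilon:X\to(0,1)$, let $u_1(x)$ be the point a fraction $\epsilon(x)$ of the way along the geodesic from $u_0(x)$ to $v(x)$. Then $u_1$ takes values in $\T(F)$. By convexity of the metric, its pointwise Lipschitz constant is at most
\[ \Lip(u_0)+\epsilon\,|dv|+|d\epsilon|\,d(u_0,v). \]
This is bounded if $\epsilon$ is a locally finite sum of bump functions with small enough coefficients.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{holo}]
The map of Lemma~\ref{energy} has finite energy, so Theorem~\ref{DM} provides an equivariant pluriharmonic map $u$.

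Let $A\cong\Z^3$ be a subgroup of $G$. Since $\rho$ is injective, $u$ induces a homotopy equivalence
\[ \widetilde X/A\to\T(F)/\rho(A) \]
of aspherical manifolds. It is nonzero on de Rham cohomology in degree 3. Hence $u$ has rank at least 3 somewhere, and so it is holomorphic or antiholomorphic. Composing with an orientation reversing mapping class if necessary, we obtain a holomorphic map $f:X\to\T(F)/\Mod(F)[3]$ that is injective on fundamental groups.

By a theorem of Imayoshi \cite{im}, holomorphic maps from a punctured disc to this quotient extend to its compactification by stable curves. Javanpeykar--Kucharczyk showed that this extension property makes every holomorphic map from a variety algebraic \cite[Corollary 3.11]{jk}. So $f$ is a morphism.

Finally, a curve in a fiber of $f$ would have trivial image in $G$. This is impossible by Fact~\ref{block}.
\end{proof}

\section{Genus at least two}

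In this section we prove Theorem~\ref{high}. Cohomology has rational coefficients. Let $\psi_i$ and $\kappa_1$ be the usual classes on $\Mb_{g,n}$, with $\kappa_1$ the pushforward of $\psi_{n+1}^2$. Let $\lambda_i$ be the Chern classes of the Hodge bundle. We use the following results.

\begin{enumerate}
\item The classes $\psi_i$ are nef, and $\kappa_1$ is ample \cite{co}.
\item The class $\kappa_1^j$ vanishes on the open stack $\M_{h,k}$ whenever $j\ge\max\{h,1\}$. This is Ionel's theorem for $h\ge2$ \cite[Theorem 0.1]{io}, and is classical for $h\le1$.
\item For $g\ge2$, the class $\lambda_g\lambda_{g-1}$ vanishes on each boundary divisor of $\Mb_g$, and $\int_{\Mb_{g,1}}\psi_1^{g-1}\lambda_g\lambda_{g-1}>0$ \cite{fa}.
\item The Hodge bundle is nef \cite{ko}. Monomials in the Chern classes of a nef bundle have nonnegative degree on subvarieties of the appropriate dimension \cite[Section 8.3]{la}.
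\end{enumerate}

On $\Mb_{g,n}$, put
\[ \beta=\lambda_g\lambda_{g-1}\,\psi_2\cdots\psi_n. \]
This class has codimension $2g-2+n$, which is $g-1$ less than the dimension. It is also considered in \cite{io}.

\begin{lem}\label{beta}
The class $\beta$ vanishes on the normalization of each boundary divisor of $\Mb_{g,n}$, and $\int\psi_1^{g-1}\beta>0$.
\end{lem}

\begin{proof}
By (3), we need only consider a divisor whose general curve has a rational tail, carrying $s\ge2$ of the marked points. There at least $s-1$ of the classes $\psi_2,\dots,\psi_n$ are pulled back from $\Mb_{0,s+1}$, which has dimension $s-2$. So their product vanishes. The second statement follows from (3) and the dilaton equation.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{high}]
Let $f:X\to\M_{h,k}$ be generically finite, and suppose that $h<g$. Take the closure of the image of $X$ in $\Mb_{g,n}\times\Mb_{h,k}$, cover it by a projective variety, and resolve singularities. We obtain a smooth projective variety $Y$ with generically finite morphisms
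\[ \pi:Y\to\Mb_{g,n},\qquad \Phi:Y\to\Mb_{h,k}, \]
where $\pi$ is surjective.

Let $Y^\circ=\pi^{-1}(\M_{g,n})$. Since $X$ is finite over $\M_{g,n}$, its image in $\M_{g,n}\times\Mb_{h,k}$ is closed. Hence $\Phi(Y^\circ)\subset\M_{h,k}$. Put $A=\Phi^*\kappa_1$. We compute $\int_YA^{g-1}\pi^*\beta$ in two ways.

First, $A^{g-1}$ vanishes on $Y^\circ$ by (2). By Deligne \cite[Corollaire 8.2.8]{de}, it is therefore a sum of Gysin images of classes on resolutions of the components of $Y-Y^\circ$. Each such component maps into a boundary divisor of $\Mb_{g,n}$, so $\pi^*\beta$ vanishes on its resolution by Lemma~\ref{beta}. The projection formula gives
\[ \int_YA^{g-1}\pi^*\beta=0. \]

Second, $A$ is nef and big, by (1) and because $\Phi$ is generically finite. Put $B=\pi^*\psi_1$. For large $m$, the class $mA-B$ is represented by an effective $\Q$-divisor $N$. We have
\[ \int_Y\big((mA)^{g-1}-B^{g-1}\big)\pi^*\beta=\sum_{j=0}^{g-2}\int_Y N\,(mA)^jB^{g-2-j}\,\pi^*\beta. \]
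The product of $N$ with nef divisor classes is a limit of classes of effective cycles. The classes $A$, $B$ and $\pi^*\psi_i$ are all nef, so each term on the right is nonnegative by (4). Therefore
\[ m^{g-1}\int_YA^{g-1}\pi^*\beta\ \ge\ \deg(\pi)\int_{\Mb_{g,n}}\psi_1^{g-1}\beta\ >\ 0, \]
a contradiction.
\end{proof}

\section{Genus one}

It remains to prove Theorem~\ref{torus}. The strategy is to let two disjoint pairs of points collide on the torus. In genus zero, a single cross-ratio detects both degenerations. We show that no such function exists on a cover of $U$.

Consider the partial compactification
\[ U^+=\{(z_1,z_2,z_3)\in E^3:\ z_2\ne0,\ z_3\ne0,\ z_1\ne z_2,\ z_1\ne z_3\}. \]
The complement of $U$ in $U^+$ consists of the smooth divisors
\[ \Delta=\{z_1=0\}\cong(E-\{0\})^2\qquad\text{and}\qquad\Delta'=\{z_2=z_3\}. \]
They meet transversally along the diagonal of $\Delta$.

Let $X^+\to U^+$ be the normalization of $U^+$ in $X$; this is a finite morphism. Near a point over $\Delta\cap\Delta'$, the variety $X^+$ is a finite quotient of a polydisc. In suitable local coordinates, this polydisc maps to $U^+$ by
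\[ (w_1,w_2,w_3)\mapsto(w_1^\ell,w_2^\ell,w_3), \]
and $\Delta$ and $\Delta'$ pull back to $\{w_1=0\}$ and $\{w_2=0\}$. There is a similar description at the other boundary points. In particular, distinct components of the preimage of $\Delta$ are disjoint.

Fix a component $D$ of the preimage of $\Delta$. It surjects onto $\Delta$, so it meets some component $D'$ of the preimage of $\Delta'$.

\begin{lem}[Extension]\label{ext}
Every morphism $u:X\to\mathbb P^1-\{0,1,\infty\}$ extends to a morphism $X^+\to\mathbb P^1$.
\end{lem}

\begin{proof}
On a polydisc as above, $u$ is the product of a unit and a monomial $w_1^aw_2^b$. If $ab<0$, then $u$ takes the value $1$ at points with $w_1w_2\ne0$, which is not allowed. So $ab\ge0$, and $u$ or $1/u$ is holomorphic on the polydisc. As $X^+$ is normal, the lemma follows.
\end{proof}

\begin{lem}[Collisions]\label{coll}
No morphism $u:X\to\mathbb P^1-\{0,1,\infty\}$ vanishes along both $D$ and $D'$.
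\end{lem}

\begin{proof}
Suppose that $u$ does. By Lemma~\ref{ext}, $u$ is regular in a neighborhood of $D$. Choose a rational function $\vartheta$ on $E$ with a simple zero at $0$. Let $\mu$ and $e$ be the orders of vanishing of $u$ and $\vartheta(z_1)$ along $D$, and put
\[ v=u^e/\vartheta(z_1)^{\mu}. \]

Near $D$, the function $\vartheta(z_1)$ has no poles and vanishes only on $D$. So in a neighborhood of $D$, the divisor of $v$ is effective, is supported over $\Delta'$, and contains $D'$. Thus $v$ restricts to a regular function on $D$. This function vanishes on $D\cap D'$, and all of its zeros lie over the diagonal of $\Delta$.

Let $\nu$ be the norm of $v|_D$ under the finite morphism $D\to\Delta$. It is a regular function on $(E-\{0\})^2$ whose zero set is nonempty and contained in the diagonal. So its zero set is the diagonal.

Now fix $w\in E-\{0\}$. The rational function $z\mapsto\nu(z,w)$ on $E$ vanishes at $w$ and has no other zero or pole away from $0$. Its divisor is therefore $m[w]-m[0]$ for some $m>0$. By Abel's theorem, $mw=0$ in $E$. This is absurd, since $E$ has points of infinite order.
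\end{proof}

\begin{proof}[Proof of Theorem~\ref{torus}]
Suppose that $f:X\to\M_{0,k}$ is injective on fundamental groups. The cross-ratios of quadruples of marked points embed $\Mb_{0,k}$ in a product of projective lines \cite{ghp}. By Lemma~\ref{ext}, $f$ therefore extends to a morphism $X^+\to\Mb_{0,k}$.

A small loop around $D$ represents a nonzero power of a Dehn twist in $P$, and so its image is essential in $\M_{0,k}$. Hence $f(D)$ lies in a boundary divisor of $\Mb_{0,k}$, and the same holds for $f(D')$.

These two divisors correspond to partitions of the marked points into two sets, each with at least two elements. The divisors meet, because $D$ and $D'$ do. So we can choose a part $I$ of the first partition and a part $J$ of the second with $I\cap J=\emptyset$. (If the partitions agree, take $J$ to be the complement of $I$.)

Choose distinct $a,b\in I$ and distinct $c,d\in J$. Both partitions separate $\{a,b\}$ from $\{c,d\}$. Writing $y_i$ for the marked points, we see that the cross-ratio
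\[ u=\frac{(y_a-y_b)(y_c-y_d)}{(y_a-y_c)(y_b-y_d)} \]
vanishes on both divisors. Then $u\circ f$ vanishes along both $D$ and $D'$, contradicting Lemma~\ref{coll}.
\end{proof}

\p{Remark.} The argument needs two disjoint pairs among the points $0,z_1,z_2,z_3$. This is why it does not reach $S_{1,3}$. By Soroko's isomorphism, the case missing from Corollary~\ref{braid} is the question of whether the Artin group of type $D_4$ virtually embeds in a braid group.

\end{document}
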